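\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\Zpbar}{\overline{\Z}_p}
\newcommand{\OX}{\cO[\![X]\!]}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

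\title[Crystalline representations with $a_p=0$]{Density of 2-dimensional crystalline representations with $a_p=0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be odd and let $K\neq\Q_p$ be a finite unramified extension of $\Q_p$. We prove that every regular 2-dimensional crystalline representation of $G_K$ is a $p$-adic limit of crystalline representations whose Frobenius has trace zero, and that every $\bar\rho:G_K\to\GL_2(\overline\F_p)$ has, in a suitable fixed weight, crystalline lifts whose slopes fill an interval. Hence the ghost theorem, the integrality of slopes and Gouv\^ea's bound do not extend from $\Q_p$ to $K$.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper asks how far the reduction of a crystalline representation controls its slope when the base field is larger than $\Q_p$. Let $p$ be odd and let $K/\Q_p$ be unramified of degree $f$. Let $\rho:G_K\to\GL_2(\Zpbar)$ be crystalline and \emph{regular}, so that its Hodge--Tate weights at the $j$-th embedding are $r_j<r_j+h_j$. We put
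$$|h|=\sum_j h_j,\qquad a_p(\rho)=p^{-\sum_j r_j}\tr\big(\varphi^f\mid D^*_{\cris}(\rho)\big),$$
and we call $\min\{v(a_p(\rho)),|h|/2\}$ the \emph{slope} of $\rho$.

For $f=1$ the control is very tight. Representations with $a_p=0$ are induced, and those of large slope have the same semisimplified reduction as the induced ones \cite{BLZ}, \cite{BL}. If $p\geq 11$ and $\bar\rho$ is reducible and very generic, Liu, Truong, Xiao and Zhao \cite{LTXZ} proved that the slopes of the crystalline lifts of $\bar\rho$ are given by the ghost series of Bergdall and Pollack \cite{BP1}. For such $\bar\rho$ it follows that:
\begin{enumerate}
\item in each weight only finitely many slopes occur;
\item the slopes are integers if the weight $k=|h|+1$ is even, as conjectured by Breuil, Buzzard and Emerton \cite[Conj.~4.1.1]{BG};
\item the slopes are at most $|h|/(p+1)$, which is Gouv\^ea's bound.
\end{enumerate}
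See \cite{Wang} for non-generic cases, and \cite[Prop.~8.7]{BP2} for the constancy of the slope on components of crystalline deformation spaces. For $f\geq2$, Dousmanis \cite{Dou} and Guzman \cite{Guz} computed reductions in large weight near split and induced representations, and Birkbeck \cite{Bir} computed slopes of Hilbert modular forms. As far as we know, it was open whether (1), (2) or (3) survives for $f\ge2$ when $\bar\rho$ is sufficiently generic, for instance when it has a single Serre weight. The following theorem shows that no condition on $\bar\rho$, or even on $\rho$ modulo $p^N$, can save them.

\begin{thm}[Theorem \ref{thm-main}]\label{thm-intro}
Assume $f\geq2$. Let $\rho:G_K\to\GL_2(\Zpbar)$ be regular crystalline, $N\geq1$ and $\delta>0$. There is a regular Hodge type $\mathbf v$, with gaps $h_j$, which has the following property. For every $a\in\Qpbar$ with
$$v(a)\geq\Big(\frac1{p^{f-1}+1}+\delta\Big)|h|,$$
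and in particular for $a=0$, there is a crystalline representation $\rho_a$ of type $\mathbf v$ with
$$\rho_a\equiv\rho \bmod p^N,\qquad \det\rho_a=\det\rho,\qquad a_p(\rho_a)=a.$$
All the $\rho_a$ lie on one irreducible component of the crystalline lifting ring.
\end{thm}

The determinant fixes the parity of each $h_j$, so even weights stay even. We deduce that the crystalline points with $a_p=0$ are Zariski dense in the generic fibre of the lifting ring of any $\bar\rho$ (Corollary \ref{cor-local}). We also deduce that, for $p$ large and inert and under the Taylor--Wiles hypothesis, an ordinary Hilbert eigenform is congruent to eigenforms of one fixed weight whose slopes fill an interval (Corollary \ref{cor-global}). The weights we construct are very large and are not parallel. We do not treat $p=2$ or ramified $K$.

Our method is to compare Kisin modules of different weights. Such a module is determined by gluing matrices on a single circle, and in \S\ref{sec-descent} we check that nearby gluing matrices give congruent representations, whatever the weights are. The argument removes tails of power series by $\varphi$-conjugation, as in \cite{Ked}, \cite{KL}, \cite{BL} and \cite[\S3]{Liu}. In \S\ref{sec-weights} we use incomplete beta functions to raise the weights while barely changing the gluing matrices. Limits of this kind for $f=1$ are studied in \cite{Ber} and \cite{CGY}. The new feature for $f\geq2$ is that the limit depends on the $p$-adic \emph{direction} in which the weights move. By varying this direction we can perform elementary operations on the Hodge filtration, and these operations generate a dense subgroup of $\SL_f$ of the coefficient field (\S\ref{sec-types}). So the filtration can be moved to a special position, where one more change of weights sets the trace free.

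\subsection{Notations}
From now on $f\geq2$, and indices $i,j$ of embeddings lie in $\Z/f\Z$. The valuation $v$ satisfies $v(p)=1$, the valuation of a matrix is the least valuation of its entries, and $\fm$ is the maximal ideal of $\Zpbar$. The coefficient field $F$ is a finite extension of $\Q_p$ containing $K$, with ring of integers $\cO$. A filtered $\varphi$-module $D$ over $F$ is a collection of filtered $F$-vector spaces $D_j$ with linear isomorphisms $\varphi:D_{j-1}\to D_j$. We set $K_\infty=K(p^{1/p^\infty})$ and $G_\infty=\Gal(\Qpbar/K_\infty)$, and
$$U^+(c)=\begin{pmatrix}1&c\\0&1\end{pmatrix},\qquad U^-(c)=\begin{pmatrix}1&0\\c&1\end{pmatrix},\qquad T(c)=\begin{pmatrix}c&0\\0&c^{-1}\end{pmatrix}.$$
On series in $u$, the map $\varphi$ is linear over the coefficients and sends $u$ to $u^p$. We write $x=u/p$, so that $\varphi(x)=p^{p-1}x^p$.

\section{Types of filtered $\varphi$-modules}\label{sec-types}

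A \emph{type} is a collection $\tau=(\alpha_j,\beta_j,r_j,k_j)_j$ with $\alpha_j,\beta_j\in F^\times$, $r_j\in\Z$ and $k_j\in\Z_{\geq1}$. For $\ell\in F^f$, let $D_\tau(\ell)$ be the filtered $\varphi$-module with $D_j=Fy_j\oplus Fw_j$ and
$$\varphi(y_{j-1})=\alpha_jy_j,\qquad \varphi(w_{j-1})=\beta_jw_j,$$
whose filtration has jumps $r_j<r_j+k_j$ and \emph{Hodge line} $\Fil^{r_j+k_j}D_j=F(w_j+\ell_jy_j)$. The \emph{ratios} of $\tau$ are the numbers $\mu_j=\beta_j/\alpha_j$, and we put $e(\tau)=\sum_j(v(\alpha_j)-r_j)$. Note that $\det D_\tau(\ell)$ does not depend on $\ell$. Two types are \emph{related} if they have isomorphic determinants, the same value of $e$, and the same ratios up to factors in $\Q_p^\times$.

\begin{lemma}\label{lem-generic}
Let $\rho$ be regular crystalline and $N\geq1$. For a suitable $F$, there is a crystalline $\rho':G_K\to\GL_2(\cO)$ with $\rho'\equiv\rho\bmod p^N$ and $\det\rho'=\det\rho$, such that $D^*_{\cris}(\rho')=D_\tau(\ell)$, all $\ell_j$ are non-zero, and $\lambda=\prod_j\mu_j$ satisfies $F=\Q_p(\lambda)$. If $\rho$ has slope $0$, we can arrange $e(\tau)=0$.
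\end{lemma}

\begin{proof}
The generic fibre of the crystalline lifting ring carries a family of filtered $\varphi$-modules, and at each closed point it is formally smooth over the deformations of the filtered $\varphi$-module \cite[Thm.~2.5.5, \S3.3]{Kis08}. By the implicit function theorem, a sufficiently small change of Frobenius on $D=D^*_{\cris}(\rho)$ therefore comes from a representation congruent to $\rho$ modulo $p^N$.

We make two such changes, both preserving the determinant. First compose $\varphi:D_{-1}\to D_0$ with a general element of $\SL(D_0)$ near $1$. Then $\varphi^f$ has distinct eigenvalues $\alpha,\beta$, and no Hodge line is an eigenline. After enlarging $F$ to contain $\alpha$ and $\beta$, the module has the form $D_\tau(\ell)$ with all $\ell_j\ne0$ and $\prod\alpha_j=\alpha$. If the slope is $0$, one eigenvalue has valuation $\sum r_j$, and we take it for $\alpha$. Next replace $(\alpha_0,\beta_0)$ by $(c^{-1}\alpha_0,c\beta_0)$ with $c\in F$ near $1$. This multiplies $\lambda$ by $c^2$, and the generators of $F$ over $\Q_p$ are dense in $F$.
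\end{proof}

Since $F\supset K\neq\Q_p$, such a $\lambda$ does not lie in $\Q_p$.

\subsection{Elementary operations}
For $\mu\in F^f$ define an endomorphism $S(\mu)$ of $F^f$ by
$$(S(\mu)\ell)_{j-1}=\ell_{j-1}-\mu_j\ell_j.$$
In terms of matrix units, $S(\mu)=1-\sum_j\mu_jE_{j-1,j}$, and $\det S(\mu)=1-\prod_j\mu_j$.

\begin{lemma}\label{lem-dense}
Let $\mu\in(F^\times)^f$, and suppose that $\lambda=\prod_j\mu_j$ generates $F$ over $\Q_p$. Then the matrices $1+c\mu_iE_{i-1,i}$, with $c\in\Q_p$ and $i\in\Z/f\Z$, generate a dense subgroup of $\SL_f(F)$.
\end{lemma}

\begin{proof}
The closure $G$ of this subgroup is a Lie group over $\Q_p$, and its Lie algebra $\mathfrak g$ contains $X_i=\mu_iE_{i-1,i}$. The iterated bracket of $X_{i+1},\dots,X_{i+f-1}$ is $\lambda\mu_i^{-1}E_{i,i-1}$. The bracket of $X_i$ with it is $\lambda(E_{i-1,i-1}-E_{i,i})$, whose adjoint action multiplies $E_{i-1,i}$ by $2\lambda$. So $\mathfrak g$ contains $\Q_p[\lambda]X_i=FE_{i-1,i}$ for all $i$. Hence $\mathfrak g=\mathfrak{sl}_f(F)$, and $G$ is open in $\SL_f(F)$.

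The additive group $\{c\in F\mid 1+cX_i\in G\}$ contains $\Q_p$. Conjugating by diagonal elements of $G$, we see that it is stable under multiplication by $1+p^n\cO$ for some $n$. So it contains $\Q_p\cdot p^n\cO=F$. Finally, the groups $1+FE_{i-1,i}$ generate $\SL_f(F)$.
\end{proof}

\section{Gluing matrices and descent}\label{sec-descent}

\subsection{Summary from \cite{Kis06}}\label{subsec-summary}
Let $\cR$ be the Robba ring over $F$ in the variable $u$, and let $\cR^{\rm int}$ be the subring of series with coefficients in $\cO$. To a filtered $\varphi$-module $D$ of rank $2$, Kisin attaches vector bundles $\cM_j=\cM_j(D)$ on the open unit disc, whose sections are meromorphic functions with values in $D_j$. We use the following facts. They are stated in \cite{Kis06} for non-negative jumps, and the general case follows by a Tate twist.

\begin{enumerate}
\item[(K1)] On the disc $v(u)>1/p$, the bundle $\cM_j$ is generated by the spaces $(1-x)^{-n}\Fil^nD_j$, $n\in\Z$. Frobenius induces an isomorphism $\varphi^*\cM_{j-1}\simeq\cM_j$ away from $u=p$. See \cite[\S1.2]{Kis06}.
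\item[(K2)] Suppose that the modules $\cM_j\otimes\cR$ have bases in which the matrices of Frobenius lie in $\GL_2(\cR^{\rm int})$. Then $D$ is weakly admissible, and these matrices define the \'etale $\varphi$-module of a $G_\infty$-stable $\cO$-lattice in $V^*_{\cris}(D)$. This is \cite[Thm.~1.3.8, Prop.~2.1.5]{Kis06}, together with the uniqueness of descent to $\cR^{\rm int}[1/p]$ in slope $0$ \cite[Thm.~6.3.3]{Ked}.
\item[(K3)] If $D$ is weakly admissible, every $G_\infty$-stable $\cO$-lattice in $V^*_{\cris}(D)$ arises in this way from bases of the $\cM_j$ on the whole disc, with matrices of Frobenius in $\GL_2(\cO[\![u]\!][\frac1{u-p}])$. See \cite[Lem.~1.3.13, Prop.~2.1.12, Lem.~2.1.15]{Kis06}.
\end{enumerate}

\subsection{Gluing matrices}
Let $\cA$ be the ring of analytic functions on the annulus $\frac12\leq v(u)\leq\frac p2$. We call $v(u)=\frac12$ the \emph{outer circle} and $v(u)=\frac p2$ the \emph{inner circle}. Then $v(x)=-\frac12$ on the outer circle and $v(x)=\frac p2-1>0$ on the inner one. The analytic functions on either circle form a Banach algebra, and $\varphi$ maps the inner algebra isometrically into the outer one. For a function on the outer circle we write $v(\sum c_nu^n)=\min_n(v(c_n)+n/2)$.

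A \emph{frame} of $D$ is a choice of bases of the $\cA$-modules $\cM_j\otimes\cA$. Fix bases of the $D_j$. Let $\Phi_j$ be the matrix of $\varphi:D_{j-1}\to D_j$, and let $P_j$ be the matrix whose columns are the vectors of the frame. The \emph{gluing matrices} of the frame are the invertible matrices
$$A_j=P_j^{-1}\Phi_j\varphi(P_{j-1})$$
of functions on the outer circle. By (K1), $D_\tau(\ell)$ has the frame
$$P_j=U^+(\ell_j)\Lambda_j,\qquad \Lambda_j=\diag\big((1-x)^{-r_j},(1-x)^{-r_j-k_j}\big),$$
and its gluing matrices are
\begin{equation}\label{eqn-A}
A_j=\Lambda_j^{-1}\diag(\alpha_j,\beta_j)\,U^+(\ell_{j-1}-\mu_j\ell_j)\,\varphi(\Lambda_{j-1}).
\end{equation}

\subsection{Descent}\label{subsec-descent}
Fix $\rho:G_K\to\GL_2(\cO)$ and $N\geq1$. We say that a filtered $\varphi$-module $D$ is \emph{close to $\rho$} if it is weakly admissible and $V^*_{\cris}(D)$ has a basis in which $G_\infty$ acts by integral matrices congruent to $\rho$ modulo $p^N$. What matters in the next proposition is that $C$ does not depend on the weights of $D'$.

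\begin{prop}\label{prop-descent}
Let $D$ be a filtered $\varphi$-module over $F$ which is close to $\rho$, and let $A_j$ be the gluing matrices of a frame of $D$. There is a constant $C$ with the following properties.
\begin{enumerate}
\item Let $D'$ be a filtered $\varphi$-module over a finite extension of $F$, having a frame whose gluing matrices satisfy $v(A'_j-A_j)\geq C$. Then $D'$ is close to $\rho$.
\item Let $A'_j$ have coefficients in $\OX[1/p]$, with its Gauss valuation, and satisfy $v(A'_j-A_j)\geq C$. Suppose that for each $z\in\fm$ the specializations at $X=z$ are gluing matrices of a filtered $\varphi$-module $D_z$. Then there is a continuous representation $G_\infty\to\GL_2(\OX)$, congruent to $\rho$ modulo $p^N$, which specializes to $V^*_{\cris}(D_z)$ for all $z\in\fm$.
\end{enumerate}
\end{prop}

\begin{proof}
We may change the frames of $D$ and $D'$ by the same matrices in $\GL_2(\cA)$. So by (K3) we may assume that $A_j\in\GL_2(\cO[\![u]\!][\frac1{u-p}])$, and that these matrices define a lattice on which $G_\infty$ acts by $\rho$ modulo $p^N$. Choose an integer $d\geq1$ such that
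$$(p-1)d/2+v(A_j)+v(A_j^{-1})\geq1\quad\text{for all }j.$$
For a matrix $Y$ of functions on the outer circle, let $Y^+$ be the sum of its terms of degree $>d$ in $u$. If $Y=Y^+$, then $Y$ converges on the disc $v(u)\geq\frac12$, and
\begin{equation}\label{eqn-contract}
v(A_j\varphi(Y)A_j^{-1})\geq v(Y)+1.
\end{equation}

Write $A'_j=(1+\Delta_j)A_j$, and take $C$ so large that $v(\Delta_j)\geq C':=N+d/2$. Consider the complete metric space of tuples $Y=(Y_j)$ with $Y_j=Y_j^+$ and $v(Y_j)\geq C'$. Changing the frame of $D'$ by $1+Y_j\in\GL_2(\cA)$ replaces $A'_j$ by $(1+Z_j)A_j$, where
$$1+Z_j=(1+Y_j)^{-1}(1+\Delta_j)(1+W_j),\qquad W_j=A_j\varphi(Y_{j-1})A_j^{-1}.$$
Now $Y_j+Z_j$ equals $\Delta_j+W_j$ plus products of at least two of $Y_j,\Delta_j,W_j$. By \eqref{eqn-contract}, the map $Y\mapsto((Y_j+Z_j)^+)_j$ is a contraction of our space. At its fixed point $Z_j^+=0$ and $v(Z_j)\geq C'$.

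Thus $Z_j$ involves only powers $u^n$ with $n\leq d$, and the coefficient of $u^n$ has valuation at least $C'-n/2$. So $Z_j$ has entries in $p^N\cR^{\rm int}$, and it has valuation at least $N$ everywhere on $0<v(u)\leq\frac12$. Hence $B_j=(1+Z_j)A_j$ is invertible on this annulus, lies in $\GL_2(\cR^{\rm int})$, and is congruent to $A_j$ modulo $p^N$. The new frame $\mathbf b_j$ satisfies $\mathbf b_j=\varphi(\mathbf b_{j-1})B_j^{-1}$ on the outer circle. By (K1), this formula extends $\mathbf b_j$ to a basis of $\cM_j(D')$ on $\frac1{2p^n}\leq v(u)\leq\frac p2$, by induction on $n$. We obtain bases over $\cR$ with matrices of Frobenius $B_j$, and (1) follows from (K2).

For (2), run the same contraction with coefficients in $\OX[1/p]$. It commutes with specialization. The matrices $B_j$ define an \'etale $\varphi$-module with coefficients in $\OX$, which modulo $p^N$ is the constant one given by the $A_j$. Applying Fontaine's equivalence to the Artinian quotients of $\OX$ gives the required representation.
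\end{proof}

\section{Change of weights and computations}\label{sec-weights}

\subsection{Incomplete beta functions}
Fix an integer $k\geq1$. For even integers $s>0$ and $t$, put $\wt k=k+t-s$ and
$$I(x)=s\int_0^x z^{s-1}(1-z)^{\wt k-1}\,dz.$$
We need two cases.

Case I: $t>s$. Then $I$ is a polynomial. Euler's beta integral gives $\sigma:=I(1)=\binom{s+\wt k-1}{s}^{-1}$, and $I-\sigma$ is divisible by $(1-x)^{\wt k}$. We put $\kappa=0$.

Case II: $t<-k$. The integrand is a rational function of degree at most $-3$ with a single pole, so it has no residue. Hence $I$ is a rational function whose only pole is at $x=1$, of order $-\wt k$. Integrating along the negative real axis gives $\kappa:=I(\infty)=\binom{-\wt k}{s}^{-1}$. In particular $v(\kappa)\leq0$.

\begin{lemma}\label{lem-beta}
Let $(s,t)$ run through a sequence of pairs in Case I or Case II. Assume that $s\to0$, $t\to0$ and $s/t\to\theta$ in $\Q_p$, and that the real absolute values satisfy $|s|\leq p^{4v(s)}$ and $|t|\leq p^{4v(t)}$. Then $x^{-s}I\to1$ on the inner circle, and $x^{-t}(I-\kappa)\to\theta$ on the outer circle.
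\end{lemma}

\begin{proof}
Let $c\in\{s,t\}$, and let $n\neq0,-c$ be an integer. We claim that
\begin{equation}\label{eqn-divisor}
v(c+n)\leq1+4\log_p|n|.
\end{equation}
If $v(n)<v(c)$, then $v(c+n)=v(n)\le\log_p|n|$. Otherwise $|c|\leq p^{4v(n)}\leq|n|^4$, so $|c+n|\leq2|n|^4$. This proves the claim.

Integrating the expansions at $0$ and at $\infty$, and using $\wt k\equiv k\bmod 2$, we get
\begin{align*}
x^{-s}I&=\sum_{n\geq0}\frac{s}{s+n}\binom{\wt k-1}{n}(-x)^n&&\text{on the inner circle},\\
x^{-t}(I-\kappa)&=\sum_{n\leq k-1}\frac{s}{t+n}\binom{\wt k-1}{k-1-n}(-x)^n&&\text{on the outer circle}.
\end{align*}
Here terms with vanishing binomial coefficient are omitted, and then no denominator vanishes. By \eqref{eqn-divisor}, a term with $n\neq0$ has valuation at least $v(s)-1-4\log_p|n|+n\,v(x)$. In both sums this is at least $v(s)$ minus a constant depending only on $p$ and $k$. The terms with $n=0$ are $1$ and $\frac st\binom{\wt k-1}{k-1}$. The latter tends to $\theta$, because $\wt k\to k$ in $\Z_p$.
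\end{proof}

\subsection{The modules $\wt D$}\label{subsec-tilde}
Fix a type $\tau$ with ratios $\mu$. Fix $\theta\in(\Q_p^\times)^f$ with $\prod_j\theta_j=p^{-f}$, a real vector $\omega=(\omega_j)$, and $m\in F^f$. We assume that each index $j$ falls into one of the following cases:
\begin{itemize}
\item[] Case I: $0<\omega_j<p\omega_{j-1}$;
\item[] Case II: $\omega_{j-1}<0<\omega_j$;
\item[] Case III: $\omega_j<0<\omega_{j-1}$ and $m_j=0$.
\end{itemize}
Since $\prod_jp\theta_j=1$, there are non-zero $\varepsilon_j\in\Z_p$ with $\varepsilon_j=p\theta_j\varepsilon_{j-1}$. For each large $n$ choose $s_j\in4\Z$ with
$$s_j\equiv p^n\varepsilon_j\bmod p^{2n},\qquad |s_j-\omega_jp^{3n}|\leq4p^{2n},$$
and set
$$t_j=ps_{j-1},\qquad d_j=(t_j-s_j)/2,\qquad \wt k_j=k_j+2d_j.$$
All limits below are for $n\to\infty$. In Cases I and II, the pairs $(s_j,t_j)$ satisfy the hypotheses of Lemma \ref{lem-beta} with $k=k_j$ and $\theta=\theta_j$. They define $I_j$, $\kappa_j$ and, in Case I, $\sigma_j$. In Case III we put $I_j=\kappa_j=\sigma_j=0$.

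We now define a filtered $\varphi$-module $\wt D$ with bases $\wt y_j,\wt w_j$. The jumps of $\wt D_j$ are $r_j-d_j$ and $r_j+k_j+d_j$, and their difference is $\wt k_j$. In Cases I and III we have $\wt k_j>0$, and we take the Hodge line $F(\wt w_j+\sigma_jm_j\wt y_j)$. In Case II we have $\wt k_j<0$, and we take the Hodge line $F\wt y_j$. The matrices of Frobenius are
\begin{equation}\label{eqn-Phi}
\wt\Phi_j=U^+(\kappa_jm_j)\,U^-(\eta_j)\,\diag(\alpha_j,\beta_j)\,T\big(p^{-(p-1)s_{j-1}/2}\big).
\end{equation}
Here $\eta_j=0$ in Cases I and III. In Case II, $\eta_j$ is any element with $v(\eta_j)\geq-1$, either of a finite extension of $F$ or of $\OX[1/p]$. Note that $\wt D$ has the same determinant as the modules $D_\tau(\ell)$.

\begin{prop}\label{prop-limit}
Suppose that $S(\theta\mu)m=S(\mu)\ell$, where $\theta\mu=(\theta_j\mu_j)_j$. Then $\wt D$ has a frame whose gluing matrices converge to the gluing matrices \eqref{eqn-A} of $D_\tau(\ell)$. The convergence is uniform in the $\eta_j$, and uniform for $m$ in a bounded set.
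\end{prop}

\begin{proof}
Put
$$\wt P_j=U^+(m_jI_j)\,T\big(x^{s_j/2}(1-x)^{d_j}\big)\,\Lambda_j.$$
Up to powers of the unit $x\in\cA^\times$, its columns are
$$(1-x)^{-(r_j-d_j)}\wt y_j\qquad\text{and}\qquad(1-x)^{-(r_j+k_j+d_j)}(\wt w_j+m_jI_j\wt y_j).$$
We have $I_j-\sigma_j\in(1-x)^{\wt k_j}\cA$ in Cases I and III, and $I_j\in(1-x)^{\wt k_j}\cA$ in Case II. So by (K1) the $\wt P_j$ form a frame of $\wt D$.

On the inner circle $\wt P_j=T(x^{s_j/2})Q_j$, where
$$Q_j=U^+(m_jx^{-s_j}I_j)\,T\big((1-x)^{d_j}\big)\,\Lambda_j.$$
As $d_j$ is even, on the outer circle $\wt P_j=U^+(\kappa_jm_j)T(x^{t_j/2})Q'_j$, where
$$Q'_j=U^+\big(m_jx^{-t_j}(I_j-\kappa_j)\big)\,T\big((1-x^{-1})^{d_j}\big)\,\Lambda_j.$$
Since $d_j\to0$ in $\Z_p$, Lemma \ref{lem-beta} gives $Q_j\to U^+(m_j)\Lambda_j$ and $Q'_j\to U^+(\theta_jm_j)\Lambda_j$. This also holds in Case III, where $m_j=0$. From \eqref{eqn-Phi} and $\varphi(x)=p^{p-1}x^p$ we find
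$$\wt P_j^{-1}\wt\Phi_j\varphi(\wt P_{j-1})=(Q_j')^{-1}\,U^-(\eta_jx^{t_j})\,\diag(\alpha_j,\beta_j)\,\varphi(Q_{j-1}).$$
In Case II we have $v(\eta_jx^{t_j})\geq|t_j|/2-1$, which tends to infinity. So in all cases the gluing matrix tends to
$$\Lambda_j^{-1}\diag(\alpha_j,\beta_j)\,U^+(m_{j-1}-\theta_j\mu_jm_j)\,\varphi(\Lambda_{j-1}),$$
with the stated uniformity. By hypothesis this is \eqref{eqn-A}.
\end{proof}

\subsection{Moving the filtration}
We keep $\rho$ and $N$ as in \S\ref{subsec-descent}.

\begin{lemma}\label{lem-move}
Let $\tau$ be a type with ratios $\mu$, and let $B\subset F^f$ be a compact set such that $D_\tau(\ell)$ is close to $\rho$ for all $\ell\in B$. Let $\theta\in(\Q_p^\times)^f$ satisfy $\prod\theta_j=p^{-f}$, and assume that $\prod\mu_j\neq p^f$. Then there is a sequence of types $\wt\tau$ related to $\tau$, all of whose ratios tend to $0$, such that $D_{\wt\tau}(m)$ is close to $\rho$ for all $m\in S(\theta\mu)^{-1}S(\mu)B$.
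\end{lemma}

\begin{proof}
Apply \S\ref{subsec-tilde} with $\omega=(1,\dots,1)$, so that every index is in Case I. In the bases $\sigma_j\wt y_j,\wt w_j$, the module $\wt D$ is $D_{\wt\tau}(m)$ for a type $\wt\tau$ which does not depend on $m$. Its ratios are
$$\wt\mu_j=\mu_j\,p^{(p-1)s_{j-1}}\,\sigma_j/\sigma_{j-1}.$$
They tend to $0$, because $s_{j-1}\sim p^{3n}$ while $|v(\sigma_j)|\leq\log_p(s_j+\wt k_j)=O(n)$. Both $\sum v(\alpha_j)$ and $\sum r_j$ have decreased by $\sum d_j=\frac{p-1}2\sum s_j$, so $\wt\tau$ is related to $\tau$.

As $\ell$ runs over $B$, the tuples \eqref{eqn-A} form a compact set. So the union of the neighbourhoods given by Proposition \ref{prop-descent} contains a uniform neighbourhood of this set. The lemma now follows from Proposition \ref{prop-limit}.
\end{proof}

Let $\mathbf e_1\in F^f$ be the vector with entry $1$ at $j=1$ and $0$ elsewhere.

\begin{prop}\label{prop-special}
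Let $\tau^0$ be a type whose ratios $\mu^0$ satisfy $F=\Q_p(\prod\mu^0_j)$. Suppose that $D_{\tau^0}(\ell^0)$ is close to $\rho$ for some $\ell^0$. Then $D_\tau(\mathbf e_1)$ is close to $\rho$ for some type $\tau$ related to $\tau^0$.
\end{prop}

\begin{proof}
For a type related to $\tau^0$ the product of the ratios is not in $\Q_p$, so all the matrices $S(\mu)$ and $S(\theta\mu)$ below are invertible. Call a non-empty compact open set $B\subset F^f$ \emph{attainable} if there is a sequence of types $\tau$ related to $\tau^0$, all of whose ratios tend to $0$, such that $D_\tau(\ell)$ is close to $\rho$ for all $\ell\in B$. By Proposition \ref{prop-descent}, $D_{\tau^0}(\ell)$ is close to $\rho$ for $\ell$ in a ball around $\ell^0$. So Lemma \ref{lem-move}, with all $\theta_j=1/p$, shows that an attainable set exists.

Let $B$ be attainable, and let $g=1+c\mu^0_iE_{i-1,i}$ with $c\in\Q_p^\times$. We claim that $gB$ is attainable. For a type $\tau$ in the sequence attached to $B$, with ratios $\mu$, put
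$$\theta_i=c\mu_i^0/\mu_i,\qquad\theta_{i+1}=p^{-f}\theta_i^{-1},\qquad\theta_j=1\quad(j\neq i,i+1).$$
These lie in $\Q_p^\times$. We have $\theta_i\mu_i=c\mu_i^0$, while $\theta_j\mu_j\to0$ along the sequence for each $j\neq i$. Hence $S(\theta\mu)^{-1}S(\mu)\to g$. The stabilizer of $B$ in $\GL_f(F)$ is open, so $S(\theta\mu)^{-1}S(\mu)B=gB$ for some $\tau$ in the sequence. Applying Lemma \ref{lem-move} to this $\tau$ proves the claim.

By Lemma \ref{lem-dense} and the openness of the stabilizer, $gB$ is attainable for every $g\in\SL_f(F)$. Since $f\geq2$, this group is transitive on the non-zero vectors. So some attainable set contains $\mathbf e_1$.
\end{proof}

\subsection{Moving the trace}\label{subsec-trace}
Let $\tau$ be a type and $\delta>0$. We apply \S\ref{subsec-tilde} once more, with
$$\ell=m=\mathbf e_1,\qquad\theta_0=p^{-f},\qquad\theta_j=1\quad(j\neq0).$$
As $\theta_1=1$, we have $S(\theta\mu)m=S(\mu)\ell$. We choose $(\omega_0,\dots,\omega_{f-1})$ near $(0,1,p,\dots,p^{f-2})$, with $\omega_0<0$ and with $\omega_j<p\omega_{j-1}$ for $2\leq j\leq f-1$. Then $j=1$ is in Case II, $j=0$ is in Case III, and the other indices are in Case I. If $\omega$ is near enough to that point, then
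\begin{equation}\label{eqn-omega}
\sum_j\omega_j>0,\qquad\frac{\omega_1-p\omega_0}{\sum_j|p\omega_{j-1}-\omega_j|}<\frac1{p^{f-1}+1}+\delta.
\end{equation}
Write $\wt D_\eta$ for the resulting module with $\eta_1=\eta$. Its Hodge type does not depend on $\eta$, and has gaps $h_j=|\wt k_j|$. We define $a_p(\wt D_\eta)$ by the formula of the introduction.

\begin{lemma}\label{lem-trace}
Let $n$ be large. Every $a\in\Qpbar$ with $v(a)\geq(\frac1{p^{f-1}+1}+\delta)|h|$ equals $a_p(\wt D_\eta)$ for some $\eta\in\Zpbar$. If $e(\tau)=0$, then the $\wt y_j$ span a weakly admissible submodule of $\wt D_\eta$ for $\eta=0$.
\end{lemma}

\begin{proof}
Put $d=\sum d_j$, $\wt\alpha=p^{-d}\prod\alpha_j$ and $\wt\beta=p^{d}\prod\beta_j$. By \eqref{eqn-Phi}, the matrix of $\varphi^f$ at the index $j=1$ is $U^+(\kappa_1)U^-(\eta)\diag(\wt\alpha,\wt\beta)$. Hence
$$\tr(\varphi^f)=\wt\alpha(1+\kappa_1\eta)+\wt\beta.$$
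By \eqref{eqn-omega} we have $d\to+\infty$, so $v(\wt\beta)>v(\wt\alpha)$. Since $v(\kappa_1)\leq0$, the trace takes every value of valuation at least $v(\wt\alpha)$ as $\eta$ runs over $\Zpbar$. The sum of the smaller jumps is $\sum r_j-d-h_1$. So $a_p$ takes every value of valuation at least $e(\tau)+h_1$. As $h_j\sim|p\omega_{j-1}-\omega_j|\,p^{3n}$, the first claim follows from \eqref{eqn-omega}.

For $\eta=0$ the span of the $\wt y_j$ is stable under $\varphi$. Its jumps are the $r_j-d_j$, and their sum is $v(\wt\alpha)-e(\tau)$. This gives the second claim.
\end{proof}

\section{Galois representations}\label{sec-galois}

\subsection{From $G_\infty$ to $G_K$}
Let $H\subset G_\infty$ be the absolute Galois group of $K_\infty(\mu_{p^\infty})$. It is normal in $G_K$, with quotient $\Z_p(1)\rtimes\Z_p^\times$. The maximal abelian quotient of $G_K/H$ is $\Gal(K(\mu_{p^\infty})/K)$, so inertia surjects onto $G_K/H$. In this subsection $\rho:G_K\to\GL_2(\cO)$ is crystalline, with $D^*_{\cris}(\rho)=D_\tau(\ell)$, all $\ell_j\neq0$, and $\lambda=\prod\mu_j\notin\Q_p$.

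\begin{lemma}\label{lem-schur}
Only scalar matrices commute with $\rho(H)$.
\end{lemma}

\begin{proof}
Otherwise $W=(\mathrm{ad}^0\rho\otimes\Qpbar)^H$ is a non-zero crystalline representation of the solvable group $G_K/H$. In a crystalline representation the image of inertia has connected Zariski closure, because a crystalline representation with finite image of inertia is unramified. By the Lie--Kolchin theorem, $W$ contains a character $\psi$. It is a crystalline character of $\Gal(K(\mu_{p^\infty})/K)$, hence an integral power of the cyclotomic character. The eigenvalues of $\varphi^f$ for $\mathrm{ad}^0\rho$ are $1$ and $\lambda^{\pm1}$, and $\lambda\notin\Q_p$, so $\psi=1$. Thus $D_\tau(\ell)$ has a non-scalar endomorphism. This is impossible, since an endomorphism preserves the three lines spanned by $y_j$, $w_j$ and $w_j+\ell_jy_j$.
\end{proof}

\begin{lemma}\label{lem-extend}
There is an integer $c\geq0$, depending only on $\rho$, such that the following holds for all $N\geq1$.
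\begin{enumerate}
\item Let $\rho':G_K\to\GL_2(\Qpbar)$ be continuous with $\det\rho'=\det\rho$. If $\rho'\equiv\rho\bmod p^{N+c}$ on $G_\infty$, then $\rho'\equiv\rho\bmod p^N$ on $G_K$.
\item Let $G_\infty\to\GL_2(\OX)$ be continuous and congruent to $\rho$ modulo $p^{N+c}$. Suppose that its specialization at each $z\in\fm$ extends to a continuous representation $\rho'_z$ of $G_K$ with determinant $\det\rho$. Then the $\rho'_z$ are the specializations of a continuous representation $G_K\to\GL_2(\OX)$ congruent to $\rho$ modulo $p^N$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\gamma\in H$, the entries of $B\rho(\gamma)-\rho(\gamma)B$ are linear forms in the matrix $B$ which vanish on scalars. By Lemma \ref{lem-schur} we can choose three such forms which are independent on the matrices of trace zero. Let $c$ be at least the valuation of their determinant on $\mathfrak{sl}_2(\cO)$.

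Let $g\in G_K$ and $B=\rho(g)^{-1}\rho'(g)$. For $\gamma\in H$ we have
$$B\rho'(\gamma)=\big(\rho(g)^{-1}\rho'(g\gamma g^{-1})\rho(g)\big)B.$$
Both $\rho'(\gamma)$ and the matrix in parentheses are congruent to $\rho(\gamma)$ modulo $p^{N+c}$. So $B$ is killed by three linear forms which are congruent to the chosen ones modulo $p^{N+c}$, and which involve $\rho'$ only through $\rho'|_H$. By Cramer's rule $B=b(1+B_1)$, where $b$ is a scalar and $B_1\equiv0\bmod p^N$ is a matrix of trace zero determined by these forms. As $\det B=1$, we get
\begin{equation}\label{eqn-extend}
\rho'(g)=\pm\rho(g)(1+B_1)\det(1+B_1)^{-1/2}.
\end{equation}
The sign is a continuous character of $G_K$ which is trivial on $G_\infty$. Since $K_\infty/K$ has no quadratic subextension, the sign is always $+$. This proves (1).

In (2), Cramer's rule and \eqref{eqn-extend} define a matrix in $\GL_2(\OX)$, congruent to $\rho(g)$ modulo $p^N$, which specializes to $\rho'_z(g)$ for all $z$. The specializations separate the points of the compact ring $\OX$, so they define its topology. Hence these matrices form a continuous representation.
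\end{proof}

\subsection{The main theorem}
For a regular Hodge type $\mathbf v$, let $R^{\mathbf v}_{\bar\rho}$ be the crystalline lifting ring of \cite{Kis08} with fixed determinant $\det\rho$.

\begin{thm}\label{thm-main}
Let $\rho:G_K\to\GL_2(\Zpbar)$ be regular crystalline, $N\geq1$ and $\delta>0$. There are regular Hodge types $\mathbf v$, with $|h|$ arbitrarily large, and for each of them an irreducible component $\mathcal C$ of $\Spec R^{\mathbf v}_{\bar\rho}[\frac1p]$, with the following properties.
\begin{enumerate}
\item For every $a\in\Qpbar$ with $v(a)\geq(\frac1{p^{f-1}+1}+\delta)|h|$, there is a point $\rho_a$ of $\mathcal C$ with $\rho_a\equiv\rho\bmod p^N$ and $a_p(\rho_a)=a$.
\item If $\rho$ has slope $0$, then $\mathcal C$ contains a reducible representation.
\end{enumerate}
\end{thm}

\begin{proof}
We may replace $\rho$ by the representation given by Lemma \ref{lem-generic}. Let $c$ be as in Lemma \ref{lem-extend}, and define closeness to $\rho$ with $N+c$ in place of $N$. By Proposition \ref{prop-special} there is a type $\tau$ such that $D_\tau(\mathbf e_1)$ is close to $\rho$ and has the same determinant as $D^*_{\cris}(\rho)$. If $\rho$ has slope $0$, then $e(\tau)=0$.

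Form the modules $\wt D_\eta$ of \S\ref{subsec-trace} with $\eta=X/p$, and let $\mathbf v$ be their Hodge type. By Proposition \ref{prop-limit}, for large $n$ their gluing matrices satisfy the hypothesis of Proposition \ref{prop-descent}(2) for $D=D_\tau(\mathbf e_1)$. That proposition and Lemma \ref{lem-extend} give a continuous representation
$$G_K\to\GL_2(\OX),$$
congruent to $\rho$ modulo $p^N$, whose specialization at $z\in\fm$ is $V^*_{\cris}(\wt D_{z/p})$. All these specializations are crystalline of type $\mathbf v$ with determinant $\det\rho$, so the representation comes from a map $R^{\mathbf v}_{\bar\rho}\to\OX$. Since $\OX$ is a domain, they lie on one irreducible component $\mathcal C$. Both (1) and (2) now follow from Lemma \ref{lem-trace}.
\end{proof}

\subsection{Residual representations and Hilbert modular forms}

\begin{cor}\label{cor-local}
Let $\bar\rho:G_K\to\GL_2(\overline\F_p)$ be any continuous representation.
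\begin{enumerate}
\item For each $\delta>0$ there is a regular Hodge type in which every rational number between $(\frac1{p^{f-1}+1}+\delta)|h|$ and $|h|/2$ is the slope of a crystalline lift of $\bar\rho$.
\item Let $R^\square_{\bar\rho}$ be the universal lifting ring. The regular crystalline lifts with $a_p=0$ are Zariski dense in $\Spec R^\square_{\bar\rho}[\frac1p]$.
\end{enumerate}
\end{cor}

Here and below $\delta$ is taken small enough that $\frac1{p^{f-1}+1}+\delta<\frac12$.

\begin{proof}
Every $\bar\rho$ has a regular crystalline lift \cite[Thm.~6.4.4]{EG}, so (1) follows from Theorem \ref{thm-main}. For (2), take an element of $R^\square_{\bar\rho}$ which vanishes at all the lifts in question. By Theorem \ref{thm-main}, its value at any regular crystalline lift is divisible by every power of $p$, and so is zero. The regular crystalline lifts are Zariski dense by \cite[Thm.~1.1]{BIP}.
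\end{proof}

Let $L$ be a totally real field of degree $f\geq2$ in which $p$ is inert. Let $g$ be a cuspidal Hilbert eigenform over $L$ of level prime to $p$, whose weights $h_j+1\geq2$ all have the same parity. Its Galois representation $\rho_g$ is regular crystalline at $p$, and $a_p(\rho_g|_{G_K})$ is the normalized eigenvalue of $T_p$, by local-global compatibility \cite{Ski}. We define the slope of $g$ to be that of $\rho_g|_{G_K}$.

\begin{cor}\label{cor-global}
There is an absolute constant $p_0$ with the following property. Suppose that $p>p_0$, that $g$ has slope $0$, and that $\bar\rho_g$ is absolutely irreducible on $G_{L(\zeta_p)}$. For each $\delta>0$ there is a weight $(h'_j+1)_j$, of the same parity as that of $g$, such that every rational number between $(\frac1{p^{f-1}+1}+\delta)|h'|$ and $|h'|/2$ is the slope of an eigenform $g'$ of this weight and of level prime to $p$, with $\bar\rho_{g'}\simeq\bar\rho_g$.
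\end{cor}

\begin{proof}
Apply Theorem \ref{thm-main} to $\rho_g|_{G_K}$, and let $\rho_a\in\mathcal C$ have the prescribed slope. The component $\mathcal C$ contains a reducible representation, so all its points are potentially diagonalizable \cite[Lem.~1.4.3]{BLGGT}.

We use \cite[Thm.~A]{FKP} for $\GL_2$, which says the following when $p$ is unramified in $L$ and larger than an absolute constant. Let $\bar r$ be a totally odd representation of $G_L$ which is absolutely irreducible on $G_{L(\zeta_p)}$. Fix a geometric lift $\psi$ of $\det\bar r$, and local lifts with determinant $\psi$ at $p$ and at the ramified places, the one at $p$ being regular de Rham. Then for each $M$ there is a lift $r$ of $\bar r$ with determinant $\psi$, unramified almost everywhere, such that $r|_{G_K}$ is congruent modulo $p^M$ to a conjugate of the given local lift, and lies on any prescribed component of the potentially semistable lifting ring through that lift.

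We take $\bar r=\bar\rho_g$ and $\psi=\det\rho_g$. Away from $p$ we use the restrictions of $\rho_g$. At $p$ we use $\rho_a$ and $\mathcal C$, which is also a component of the semistable lifting ring because the two rings have the same dimension. The function $a_p$ belongs to $R^{\mathbf v}_{\bar\rho}[\frac1p]$ by \cite[Thm.~2.5.5]{Kis08}. So for large $M$ the slope of $r|_{G_K}$ equals that of $\rho_a$.

Now $r$ and $\rho_g$ are regular, totally odd and potentially diagonalizable at $p$, and they have the same reduction, which is absolutely irreducible on $G_{L(\zeta_p)}$. For $p\geq7$ these conditions imply that $r$ is modular, by \cite[Thm.~4.2.1]{BLGGT} over a suitable CM quadratic extension of $L$ and descent \cite[Lem.~2.2.2]{BLGGT}. Since $r$ is crystalline at $p$, the corresponding newform $g'$ has level prime to $p$ \cite{Ski}.
\end{proof}

The tame level of $g'$ is not controlled. Over $\Q$, by contrast, in the situation of \cite{LTXZ} the positive slopes that occur for a given weight and residual representation lie in a finite set which is independent of the tame level.

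\begin{thebibliography}{99}

\bibitem{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty and R.~Taylor. Potential automorphy and change of weight. \emph{Ann. of Math.} 179 (2014).

\bibitem{BL} J.~Bergdall and B.~Levin. Reductions of some two-dimensional crystalline representations via Kisin modules. arXiv:1908.09036.

\bibitem{BP1} J.~Bergdall and R.~Pollack. Slopes of modular forms and the ghost conjecture. \emph{Int. Math. Res. Not.} (2019).

\bibitem{BP2} J.~Bergdall and R.~Pollack. On the variation of slopes over moduli stacks of Galois representations. arXiv:2609.12281.

\bibitem{Ber} L.~Berger. Local constancy for the reduction mod $p$ of 2-dimensional crystalline representations. \emph{Bull. Lond. Math. Soc.} 44 (2012).

\bibitem{BLZ} L.~Berger, H.~Li and H.~J.~Zhu. Construction of some families of 2-dimensional crystalline representations. \emph{Math. Ann.} 329 (2004).

\bibitem{Bir} C.~Birkbeck. Slopes of overconvergent Hilbert modular forms. arXiv:1710.09769.

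\bibitem{BIP} G.~B\"ockle, A.~Iyengar and V.~Pa\v{s}k\={u}nas. Zariski density of crystalline points. \emph{Proc. Natl. Acad. Sci. USA} 120 (2023).

\bibitem{BG} K.~Buzzard and T.~Gee. Slopes of modular forms. In \emph{Families of automorphic forms and the trace formula}, Springer, 2016.

\bibitem{CGY} A.~Chitrao, E.~Ghate and S.~Yasuda. Semi-stable representations as limits of crystalline representations. arXiv:2109.13676.

\bibitem{Dou} G.~Dousmanis. On reductions of families of crystalline Galois representations. arXiv:0805.1634.

\bibitem{EG} M.~Emerton and T.~Gee. \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}. Ann. of Math. Stud. 215, 2023.

\bibitem{FKP} N.~Fakhruddin, C.~Khare and S.~Patrikis. Relative deformation theory, relative Selmer groups, and lifting irreducible Galois representations. \emph{Duke Math. J.} 170 (2021).

\bibitem{Guz} A.~Guzman. Reductions of some crystalline representations in the unramified setting. arXiv:2410.00729.

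\bibitem{Ked} K.~S.~Kedlaya. Slope filtrations revisited. \emph{Doc. Math.} 10 (2005).

\bibitem{KL} K.~S.~Kedlaya and R.~Liu. On families of $(\varphi,\Gamma)$-modules. \emph{Algebra Number Theory} 4 (2010).

\bibitem{Kis06} M.~Kisin. Crystalline representations and $F$-crystals. In \emph{Algebraic geometry and number theory}, Progr. Math. 253, 2006.

\bibitem{Kis08} M.~Kisin. Potentially semi-stable deformation rings. \emph{J. Amer. Math. Soc.} 21 (2008).

\bibitem{LTXZ} R.~Liu, N.~X.~Truong, L.~Xiao and B.~Zhao. Slopes of modular forms and geometry of eigencurves. arXiv:2302.07697.

\bibitem{Liu} T.~Liu. Reductions of certain 3-dimensional crystalline representations. arXiv preprint, 2021.

\bibitem{Ski} C.~Skinner. A note on the $p$-adic Galois representations attached to Hilbert modular forms. \emph{Doc. Math.} 14 (2009).

\bibitem{Wang} L.~Wang. The local and global ghost theorems in the non-generic case. arXiv:2609.16714.

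\end{thebibliography}

\end{document}
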